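\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathsf M}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title{On the Kalton--Roberts theorem in higher degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Ext^n(X,\mathbb K)=0$ in the category of quasi-Banach spaces for every $\mathcal L_\infty$-space $X$ and every $n\geq1$. The case $n=1$ is the theorem of Kalton and Roberts. More generally, we solve the higher order three-space problem for local convexity for all Banach spaces $X$ with local unconditional structure: $\Ext^n(X,\mathbb K)$ vanishes for every $n\geq1$ if $X^*$ has finite cotype, and for no $n$ otherwise. In the first case the Banach and quasi-Banach extension groups of $X$ by any Banach space agree in all degrees. The second case includes $\ell_1$, for which the result was obtained by Kalton, Ribe and Roberts when $n=1$ and by Cabello S\'anchez, Castillo, Corr\^ea, Ferenczi and Garc\'ia when $n=2$.
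\end{abstract}

\maketitle

\section{Preliminaries}

An $n$-extension of $X$ by $Y$ is an exact sequence
$$0\to Y\to Z_{n-1}\to\cdots\to Z_0\to X\to0$$
of quasi-Banach spaces and operators. The Yoneda classes of $n$-extensions form the vector space $\Ext^n(X,Y)$. If only $p$-normable spaces are admitted, $0<p\leq1$, we write $\Ext_p^n(X,Y)$; thus $\Ext_1^n$ refers to Banach spaces. See \cite{CC,CCCFG,Tre} for these notions and their long exact sequences. By the Aoki--Rolewicz theorem, any finitely many quasi-Banach spaces are $p$-normable for a common $p$. Hence $\Ext^n$ is the direct limit of the $\Ext^n_p$ as $p$ decreases to $0$.

Every $p$-Banach space $X$ has a \emph{$p$-resolution}, that is, an exact sequence
$$\cdots\stackrel d\longrightarrow P_1\stackrel d\longrightarrow P_0\stackrel\pi\longrightarrow X\longrightarrow0,\qquad P_j=\ell_p(I_j).$$
The $P_j$ are projective among $p$-Banach spaces, so $\Ext_p^n(X,Y)$ is the $n$-th cohomology of the complex of operator spaces $\mathfrak L(P_\bullet,Y)$. For $q<p$, the natural map $\Ext_p^n\to\Ext_q^n$ is induced by any chain map over the identity from a $q$-resolution to a $p$-resolution. We work with real scalars. This is no loss, because a complex $p$-resolution is also a real one, and taking real parts identifies its complex dual with its real dual.

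By the open mapping theorem, each arrow of an exact sequence has a bounded homogeneous selection on its range. The usual inductive construction of chain maps and homotopies consists in applying such selections to the images of basis vectors, so it comes with norm estimates. We will use this repeatedly.

Given an abelian group $G$, let $B_m(G)$ be the real vector space with basis $\{[x]:x\in G^m\}$, and $B_m(G;\Q)$ the rational one. These spaces form the \emph{bar complex}, with boundary $\partial=\sum_{i=0}^m(-1)^i\partial_i$. Here $\partial_0$ deletes the first entry, $\partial_m$ deletes the last one, and the remaining $\partial_i$ add the entries in places $i$ and $i+1$. Functions on $G^m$ are identified with linear forms on $B_m(G)$. For $x\in X^m$ put $\|x\|=\max_l\|x_l\|$. Homogeneous selections in a $p$-resolution give, by induction, linear maps $\theta_j:B_{j+1}(X)\to P_j$ such that
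\begin{equation}\label{theta}
\pi\theta_0[x]=x,\quad d\theta_j=\theta_{j-1}\partial,\quad\theta_j[-x]=-\theta_j[x],\quad\|\theta_j[x]\|\leq C_j\|x\|.
\end{equation}
A functional $\psi\in P_n^*$ with $\psi d=0$ thus produces a cocycle $\psi\theta_n$ on $X^{n+1}$. For $n=1$ this is the Cauchy difference of a quasi-linear map. We need to know that, in every degree, the cocycle determines the extension.

To that end we enlarge the category. A \emph{weighted set} is a set $S$ with a function $w:S\to[2,\infty)$. A morphism $(S,w)\to(S',w')$ is a map $f$ such that $w'\circ f\leq w^k$ for some $k$. We restrict the cardinality of $S$ by a fixed cardinal larger than that of all spaces under consideration, and call $\mathcal A$ the abelian category of presheaves of $\Q$-vector spaces on weighted sets.

Let $G$ be an abelian group with a length, that is, a nonnegative, symmetric, subadditive function $|\cdot|$ vanishing at $0$. On a $p$-Banach space we use $|x|=\|x\|^p$. Let $\underline G(S)$ be the group of maps $f:S\to G$ with $|f|\leq w^k$ for some $k$. Give $G^m$ the length $|x|=\sum_l|x_l|$ and the weight $2+|x|$. The presheaf $S\mapsto B_m(\underline G(S);\Q)$ is free on the presheaf represented by $G^m$. By Yoneda's lemma it is projective in $\mathcal A$, and its morphisms into $\underline\R$ are the functions of polynomial growth on $G^m$.

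We recall two algebraic facts. The rational homology of an abelian group is $G\otimes\Q$ in degree $1$, and in each degree $m$ it is spanned by the antisymmetrizations of the symbols $[x_1,\dots,x_m]$ \cite[Thm.~V.6.4]{Bro}. The first Eulerian idempotents $e_m\in\Q[S_m]$, acting by permutation of entries, commute with $\partial$; moreover $e_1=1$, and $e_m$ annihilates antisymmetrizations for $m\geq2$ \cite[\S4.5]{Lod}. It follows that the Harrison complex
$$\mathsf H_j(G)=e_{j+1}B_{j+1}(\underline G;\Q),\qquad j\geq0,$$
is a projective resolution of $\underline G\otimes\Q$. Therefore
$$E^n(G):=\Ext^n_{\mathcal A}(\underline G\otimes\Q,\underline\R)$$
is computed by the functions $c$ of polynomial growth on $G^{n+1}$ with $ce_{n+1}=c$.

The next lemma is a scalar, non-topological relative of the main theorem of Clausen and Scholze on liquid vector spaces \cite[Thm.~9.1]{Sch}. The use of a functorial resolution, and the idea of combining multiplication by an integer with a splitting into many small pieces, are theirs. The first part of the proof is the usual combing argument, as in \cite{Mey}.

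\begin{lemma}\label{lp}
If $0<p<1$ and $n\geq1$ then $E^n(\ell_p(I))=0$.
\end{lemma}

\begin{proof}
Let $L\subset\ell_p(I)$ be the group of finitely supported integer families, and give $G=\ell_p(I)/L$ the length $\sum_i\operatorname{dist}(x_i,\Z)^p$. The quotient map has a length preserving selection, so $0\to\underline L\to\underline{\ell_p(I)}\to\underline G\to0$ is exact. It is enough to show that $E^n(L)=E^n(G)=0$.

\emph{The group $L$.} Polynomial growth on $L$ can be measured with $\|\cdot\|_1$. Let $D_m$ be the rational vector space on $L^{m+1}$, with the simplicial boundary. Its quotient by translations is the bar complex. Let $K$ be the rational cellular complex of the tiling of $\R^{(I)}$ by unit cubes, and order $I$ linearly. The standard triangulation of cubes is a translation invariant chain map $g:K\to D$, and the image of a cube in the bar complex is an antisymmetrization. Moving the coordinates to $0$ one after another gives a contraction $s$ of the augmented complex $K$. It sends a cube based at $x$ to a signed sum of at most $\|x\|_1$ cubes, based at points of norm at most $\|x\|_1$.

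Let $\kappa$ be the cone with vertex $0$ in $D$. Define translation invariant maps $f:D_m\to K_m$ and $h:D_m\to D_{m+1}$ by $f=1$ and $h=0$ in degree $0$, and by
$$f\sigma=sf\partial\sigma,\qquad h\sigma=\kappa(\sigma-gf\sigma-h\partial\sigma)$$
for $\sigma=(0,y_1,\dots,y_m)$. Then $1-gf=\partial h+h\partial$. By induction on $m$, the sum of the absolute values of the coefficients of $f\sigma$ and $h\sigma$, and the norms of the vertices occurring in them, are bounded by a polynomial in $\max_l\|y_l\|_1$. A cocycle $c=ce_{n+1}$ vanishes on antisymmetrizations, so $cg=0$. Hence $c=(che_n)\partial$, and $che_n$ has polynomial growth if $c$ has.

\emph{The group $G$.} Let $c=ce_{n+1}$ be a cocycle, normalized so that $|c(x)|\leq(1+|x|)^k$ for an integer $k\geq1$. Let $M$ be a large integer and $N=\lceil M^p\rceil$. The chain maps
$$\mathsf H(\mathrm{pr}_1+\dots+\mathrm{pr}_N)\qquad\text{and}\qquad M^{-1}\sum_{a=1}^N\mathsf H(M\,\mathrm{pr}_a)$$
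from $\mathsf H(G^N)$ to $\mathsf H(G)$ lie over the same morphism, so there is a homotopy $h$ between them. By Yoneda's lemma, $h$ is in each degree a finite linear combination of maps of polynomial growth. Every colouring $\chi:I\to\{1,\dots,N\}$ defines a length preserving homomorphism $\iota_\chi:G\to G^N$ by $\iota_\chi x=(x1_{\{\chi=a\}})_a$. Composing with it we obtain
$$c-T_\chi c=(ch\iota_\chi)\partial,\qquad\text{where}\quad T_\chi c(x)=M^{-1}\sum_{a=1}^Nc(Mx1_{\{\chi=a\}}).$$
Extend the expectation over independent uniform colours to a positive linear form on all bounded functions of $\chi$, and apply it to this identity. We get $c-Tc=(Rc)\partial$, where $T$ and $R$ are linear, $Tc$ is again a cocycle of the Harrison complex, and $|Rc(y)|\leq C(1+|y|)^{k'}$ with $C,k'$ independent of the normalized cocycle $c$.

Fix $x\in G^{n+1}$ and a colour $a$. The random variable $\zeta=|Mx1_{\{\chi=a\}}|$ has the form $\sum_it_i\xi_i$, where the $\xi_i$ are independent Bernoulli variables of mean $1/N$, $0\leq t_i\leq n+1$ and $\sum_it_i\leq M^p|x|$. Thus $\E\zeta\leq|x|$. By independence,
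$$\E\zeta^l=\sum_it_i\,\E(\xi_i\zeta^{l-1})\leq\E\zeta\cdot\E(\zeta+n+1)^{l-1},$$
and induction on $l$ gives $\|\zeta\|_{L_k}\leq|x|+k(n+1)$. Consequently
$$|Tc(x)|\leq\frac NM\big(1+k(n+1)\big)^k(1+|x|)^k\leq\frac12(1+|x|)^k$$
if $M$ is large enough, because $p<1$. Iterating, $c=\big(\sum_{l\geq0}RT^lc\big)\partial$, and the sum has polynomial growth.
\end{proof}

\begin{prop}\label{comp}
Let $0<p<1$, let $P$ be a $p$-resolution of $X$ and let $n\geq1$.
\begin{enumerate}
\item The natural map $\Ext_p^n(X,\R)\to\Ext^n(X,\R)$ is bijective.
\item Let $\psi\in P_n^*$ satisfy $\psi d=0$. If $\psi\theta_n=b\partial$ for a function $b$ of polynomial growth on $X^n$, then $\psi$ represents $0$ in $\Ext_p^n(X,\R)$.
\end{enumerate}
\end{prop}

\begin{proof}
Bounded selections show that $\underline P$ is a resolution of $\underline X$ in $\mathcal A$. Its terms are acyclic for $\Hom(\cdot,\underline\R)$ by Lemma \ref{lp}. Also $\Hom(\underline{P_j},\underline\R)=E^0(P_j)=P_j^*$, since an additive function which is bounded on the unit ball is linear and continuous. Hence every chain map $\mathsf H(X)\to\underline P$ over the identity induces an isomorphism $\Ext_p^n(X,\R)\to E^n(X)$. The restriction of $\theta$ is such a map, and (2) follows. These isomorphisms are compatible with the passage from $p$ to $q<p$, because lifts from a projective resolution are unique up to homotopy. This gives (1).
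\end{proof}

Our second tool is a family of high dimensional expanders. Consider a product of $n$ regular trees of degrees $r_1,\dots,r_n$, the vertices of each tree being divided into even and odd ones. Let $\Sigma$ be a finite quotient of this product by a group that acts freely and preserves directions and parities. For $J\subset\{1,\dots,n\}$, let $\Sigma_J$ be the set of cubes of $\Sigma$ with directions $J$, and let $V=\Sigma_\emptyset$ be the vertex set. Each vertex lies in $r_J=\prod_{i\in J}r_i$ cubes of $\Sigma_J$.

A cube of $\Sigma_J$ has a parity in each direction outside $J$. We call $\E_J$ the conditional expectation on $\ell_2(\Sigma_J)$ with respect to these parities. The $2^n$ parity classes of $V$ have the same size. For $i\notin J$, let $\M_{i,J}f(\sigma)$ be the mean of $f$ over the faces opposite to $\sigma$ in the $r_i$ cubes of $\Sigma_{J\cup\{i\}}$ that contain $\sigma$. This operator commutes with $\E_J$.

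The Ramanujan cubical complexes of Jordan and Livn\'e \cite[\S\S2--3]{JL} provide the following: \emph{for every $n$ and every $0<\lambda<1$ there are degrees $r_1,\dots,r_n$, and complexes $\Sigma$ with these degrees and with $|V|$ arbitrarily large, such that}
\begin{equation}\label{gap}
\|\M_{i,J}(1-\E_J)\|_{\ell_2\to\ell_2}\leq\lambda\qquad\text{for all $J$ and all }i\notin J.
\end{equation}
To be specific, take distinct large primes $q_i$, put $r_i=q_i+1$, and divide by a torsion-free congruence subgroup of the norm one Hamilton quaternions over $\Z[1/(q_1\cdots q_n)]$. This is a cocompact lattice in $\prod_i\mathrm{SL}_2(\Q_{q_i})$. By strong approximation, the components of the graph that defines $\M_{i,J}$ are determined by the parities outside $J\cup\{i\}$. Each component is a congruence quotient of the $i$-th tree, and so a bipartite Ramanujan graph (see also \cite[Ch.~7]{Lub}). The norm in (\ref{gap}) is therefore at most $2\sqrt{q_i}/(q_i+1)$.

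Orient edges from even to odd. Both $j$-chains and $j$-cochains with values in a quasi-normed space $Y$ are then functions on the $j$-dimensional cubes. We denote their spaces by $C_j(\Sigma;Y)$ and $C^j(\Sigma;Y)$, the boundary by $\partial_\Sigma$ and the coboundary by $\delta$. In degree $0$, the coboundaries are by convention the constants, and the cycles are the functions of mean zero. Put
$$\|\alpha\|_t=\Big(\frac1{|V|}\sum_\sigma\|\alpha(\sigma)\|^t\Big)^{1/t},\qquad[\alpha]_t=\inf\{\|\alpha-\beta\|_t:\beta\text{ is a coboundary}\}.$$
Constants called $C$ may depend on $n$, $\lambda$ and the degrees, but never on $\Sigma$.

\begin{lemma}\label{two}
Every scalar cochain $\alpha$ of degree $0\leq j<n$ satisfies $[\alpha]_2\leq C\|\delta\alpha\|_2$.
\end{lemma}

\begin{proof}
Let $\delta_i$ be the part of $\delta$ in direction $i$, and $\alpha_J$ the restriction of $\alpha$ to $\Sigma_J$. The Laplacian is the sum of the partial Laplacians \cite[\S1]{JL}, that is,
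$$\|\delta\alpha\|_2^2+\|\delta^*\alpha\|_2^2=\sum_{|J|=j}\Big(\sum_{i\notin J}\|\delta_i\alpha_J\|_2^2+\sum_{l\in J}\|\delta_l^*\alpha_J\|_2^2\Big),$$
where $\delta^*=0$ in degree $0$. After subtracting a coboundary we may assume $\delta^*\alpha=0$. Given $J$, choose $i\notin J$. On $\ell_2(\Sigma_J)$ we have $\delta_i^*\delta_i=r_i(1-\M_{i,J})$, so (\ref{gap}) gives $\|(1-\E_J)\alpha_J\|_2\leq C\|\delta\alpha\|_2$.

If $j\geq1$, choose $l\in J$. The $r_l$ summands in each value of $\delta_l^*\E_J\alpha_J$ are equal, whence
$$\|\E_J\alpha_J\|_2\leq\|\delta_l^*\E_J\alpha_J\|_2\leq\|\delta_l^*\alpha_J\|_2+C\|(1-\E_J)\alpha_J\|_2\leq C\|\delta\alpha\|_2.$$
If $j=0$, we have $\|\delta\E_\emptyset\alpha\|_2\leq C\|\delta\alpha\|_2$. So the $2^n$ values of $\E_\emptyset\alpha$ differ from each other by at most $C\|\delta\alpha\|_2$.
\end{proof}

\begin{defn}
A Banach space $Y$ has \emph{local unconditional structure} (l.u.st.), in the sense of Gordon and Lewis, if there is a constant $\Lambda$ such that the inclusion of each finite dimensional subspace $F\subset Y$ factors as $F\stackrel u\to U\stackrel w\to Y$, where $U$ is some $\R^m$ with a lattice norm, $\|u\|\leq\Lambda$ and $\|w\|\leq1$.
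\end{defn}

Banach lattices and $\mathcal L_p$-spaces, $1\leq p\leq\infty$, have l.u.st., and a space has it if and only if its dual does \cite[Ch.~17]{DJT}. The dual of an $\mathcal L_\infty$-space is an $\mathcal L_1$-space and so has cotype $2$.

\section{Results for $\mathcal L_\infty$-spaces and Banach lattices}

A quasi-Banach space $X$ is a $K$-space if $\Ext^1(X,\R)=0$. For a Banach space this means that all its extensions by the line are locally convex. Kalton \cite{Kal} proved that Banach spaces of nontrivial type are $K$-spaces, and Kalton and Roberts \cite{KR} used concentrator graphs to obtain the same for $\mathcal L_\infty$-spaces. Kalton later conjectured that the relevant condition is that $X^*$ have finite cotype \cite{KalH}. The problem in degree two, called the four-space problem for local convexity, was studied in \cite{CCCFG}, where it is shown that $\Ext^2(\ell_1,\R)\neq0$. This leaves the question of whether the Kalton--Roberts theorem persists in degrees $n\geq2$, which to our knowledge was open even for $\Ext^2(c_0,\R)$. Vanishing in higher degrees is not a formal consequence of vanishing in degree one, as Proposition \ref{levels} will show.

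The role of the concentrators will be played by the complexes $\Sigma$, for which we need a version of Lemma \ref{two} with values in $X^*$. For a scalar $j$-cochain $\gamma$ and $v\in V$ put
$$S\gamma(v)=\sum_{|J|=j}\frac1{r_J}\sum_{\sigma\in\Sigma_J,\ \sigma\ni v}|\gamma(\sigma)|^{1/2}.$$
The map $S$ is subadditive, and
\begin{equation}\label{S}
C^{-1}\max_{\sigma\ni v}|\gamma(\sigma)|\leq S\gamma(v)^2\leq C\sum_{\sigma\ni v}|\gamma(\sigma)|.
\end{equation}
Call $\alpha$ \emph{minimal} if adding a coboundary cannot decrease $\|S\alpha\|_1$. By compactness, every scalar cochain differs from a minimal one by a coboundary. Let $\M=n^{-1}\sum_i\M_{i,\emptyset}$ and $A=n^22^n$. It will be essential that $A$ does not depend on the degrees.

The next proof adapts the method of locally minimal cochains of \cite{KKL,EK} (see \cite{DLV} for cubical complexes), together with the averaging over cones of \cite{Gro}.

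\begin{lemma}\label{point}
If $\alpha$ is minimal of degree $0\leq j<n$, then $S\alpha\leq A(\M S\alpha+S\delta\alpha)$ at every vertex.
\end{lemma}

\begin{proof}
Fix $v\in V$. The cochains supported on the cubes that contain $v$ form a subcomplex. Up to signs it is the tensor product of the complexes $\R\to\R^{r_i}$, $1\mapsto(1,\dots,1)$. Choose an edge $a_i$ at $v$ in each direction $i$. Let $k_i:\R^{r_i}\to\R$ be evaluation at $a_i$, and let $t_i=1-\delta k_i-k_i\delta$. The map $t_i$ vanishes in degree $0$, and in degree $1$ it is $f\mapsto f-f(a_i)$. With the usual signs, the operator
$$K_a=\sum_it_1\otimes\dots\otimes t_{i-1}\otimes k_i\otimes1\otimes\dots\otimes1$$
satisfies $\delta K_a+K_a\delta=1-t_1\otimes\dots\otimes t_n$. This is the identity in degrees less than $n$.

Let $\gamma$ be the restriction of $\alpha$ to the cubes containing $v$. The cochain $\alpha-\delta K_a\gamma$ equals $K_a\delta\gamma$ on those cubes and $\alpha$ on all others. Since $\|S\alpha\|_1$ is a constant multiple of $\sum_Jr_J^{-1}\sum_{\sigma\in\Sigma_J}|\alpha(\sigma)|^{1/2}$, minimality gives
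$$S\alpha(v)\leq S(K_a\delta\gamma)(v)\qquad\text{for every }a=(a_1,\dots,a_n).$$

Let $\sigma\in\Sigma_J$ contain $v$, with $|J|=j$, and let $i$ be the least index outside $J$. Then $K_a\delta\gamma(\sigma)$ is a signed sum of $2^{i-1}$ values of $\delta\gamma$. They are taken at the cubes obtained from $\sigma$ by adding the edge $a_i$ and replacing some of its first $i-1$ edges at $v$ by the corresponding $a_l$. If $\sigma$ and $a$ are uniformly distributed, each of these cubes is uniformly distributed among the cubes of $\Sigma_{J\cup\{i\}}$ containing $v$. A given set $J\cup\{i\}$ arises from at most $n$ sets $J$, so averaging over $a$ yields
$$S\alpha(v)\leq n2^nS\delta\gamma(v).$$

Finally, if a $(j+1)$-cube $\tau$ contains $v$, then $\delta\gamma(\tau)=\delta\alpha(\tau)+\sum_i\pm\alpha(\tau^i)$, where $\tau^i$ is the face of $\tau$ opposite to $v$ in direction $i$. Once the edge $vv'$ of $\tau$ in direction $i$ is fixed, $\tau\mapsto\tau^i$ is a bijection onto the $j$-cubes at $v'$ that do not have direction $i$. Hence $S\delta\gamma(v)\leq S\delta\alpha(v)+\sum_i\M_{i,\emptyset}S\alpha(v)$.
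\end{proof}

The square root turns an $\ell_1$ estimate for $\alpha$ into an $\ell_2$ estimate for $S\alpha$, to which (\ref{gap}) applies. The resulting scalar inequality is close to the vanishing theorems with $L_1$ coefficients for lattices in semisimple groups, proved by other means in \cite{BBBS}. We do not use those results.

\begin{lemma}\label{one}
Suppose $A^2\lambda\leq1/2$. If $\alpha$ is minimal of degree $0\leq j<n$, then $\|S\alpha\|_1^2\leq C\|\delta\alpha\|_1$.
\end{lemma}

\begin{proof}
Put $g=S\alpha$, $h=S\delta\alpha$ and $\varepsilon=\|\delta\alpha\|_1$, and normalize so that $\|g\|_1=1$. We must bound $\varepsilon$ from below, so assume $\varepsilon\leq1$. By (\ref{S}), every cochain $\gamma$ satisfies $\|S\gamma\|_1\leq\|S\gamma\|_2\leq C\|\gamma\|_1^{1/2}$. Thus $\|h\|_2\leq C\varepsilon^{1/2}$ and, by minimality, $[\alpha]_1\geq1/C$.

We have $0\leq\E_\emptyset g\leq2^n$. Lemma \ref{point} and (\ref{gap}) give $\|g\|_2\leq A(\lambda\|g\|_2+2^n+\|h\|_2)$, so $\|g\|_2\leq C$. Since $\M$ is positive, we can iterate Lemma \ref{point} to get, for every $k\geq1$,
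$$g\leq2^nA^k+f,\qquad f=A^k|\M^k(g-\E_\emptyset g)|+\sum_{l<k}A^{l+1}\M^lh.$$
Here $\|f\|_2\leq C\eta$, where $\eta=(A\lambda)^k+kA^k\varepsilon^{1/2}$. This constant and the following ones are independent of $k$. By (\ref{S}), truncation gives $\alpha=\alpha'+\alpha''$ with $\|\alpha'\|_\infty\leq CA^{2k}$ and $\|\alpha''\|_1\leq C\eta^2$. Then
$$\|\delta\alpha'\|_2^2\leq\|\delta\alpha'\|_\infty\|\delta\alpha'\|_1\leq CA^{2k}(\varepsilon+C\eta^2)\leq CA^{2k}\eta^2.$$
By Lemma \ref{two},
$$1/C\leq[\alpha]_1\leq C[\alpha']_2+\|\alpha''\|_1\leq C(A^k\eta+\eta^2).$$
But $\eta\leq A^k\eta\leq2^{-k}+kA^{2k}\varepsilon^{1/2}$. Fixing $k$ large enough, we obtain a positive lower bound for $\varepsilon$ that is independent of $\Sigma$ and $\alpha$.
\end{proof}

We now pass to vector values. The spectral gap is transferred by interpolation, as in \cite{Pis2}.

\begin{lemma}\label{fill}
Let $X$ be a Banach space with l.u.st.\ whose dual has finite cotype, and let $n\geq1$. If $\lambda$ is small enough, there is a constant $C$, independent of $\Sigma$, such that every cycle $f\in C_j(\Sigma;X)$ with $0\leq j<n$ can be written as $f=\partial_\Sigma f'$ with $\|f'\|_2\leq C\|f\|_2$.
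\end{lemma}

\begin{proof}
Let $X^*$ have cotype $q\geq2$ and fix $s>q$. Assume $A^2\lambda\leq1/2$ and $2A\lambda^{1/s}\leq1/2$. We first prove that
\begin{equation}\label{vec}
[\alpha]_2\leq C\|\delta\alpha\|_2\qquad\text{for all }\alpha\in C^j(\Sigma;X^*),\ 0\leq j<n.
\end{equation}

Let $F$ be the span of the values of $\alpha$, and take a factorization $F\stackrel u\to U\stackrel w\to X^*$ given by l.u.st. Delete the coordinates of $U$ that $w$ annihilates, and replace the norm of $y\in U$ by $\sup\{\|wz\|:|z|\leq|y|\}$. The bounds for $u$ and $w$ remain valid. By the cotype inequality in $X^*$, the new lattice norm satisfies a lower $q$-estimate. After one more renorming, with constants depending only on $X$ and $s$, we may assume that $U$ is $s$-concave with constant $1$ \cite[1.f.7 and 1.d.8]{LT}.

Let $U'$ be the $2$-convexification of $U$, with norm $\|y^2\|_U^{1/2}$. It is $2$-convex and $2s$-concave with constants $1$. Pisier's theorem \cite{Pis} says that a complex lattice which is $t'$-convex and $t$-concave with constants $1$, where $2<t<\infty$ and $1/t+1/t'=1$, is isometrically a complex interpolation space $[U_0,H]_{2/t}$ with $H$ a Hilbert space. So the complexification of $U'$ is $[U_0,H]_{1/s}$. Since $s>2$, the complexification of $\ell_4(V;U')$ is $[\ell_r(V;U_0),\ell_2(V;H)]_{1/s}$ for a suitable $r\geq4$. The operator $\M(1-\E_\emptyset)$ has norm at most $2$ on the first space and at most $\lambda$ on the second. Its norm on $\ell_4(V;U')$ is therefore at most $2\lambda^{1/s}$.

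Add a coboundary to $u\alpha$ so as to obtain a cochain $\beta$ all of whose coordinates are minimal. Define $g=S\beta$ and $h=S\delta\beta$ coordinatewise, and regard them as elements of $\ell_4(V;U')$. By (\ref{S}),
$$\|\beta\|_2\leq C\|g\|_4^2,\qquad\|h\|_4^2\leq C\|\delta\beta\|_2.$$
Lemma \ref{one}, applied to each coordinate, gives $\E_\emptyset g\leq Cy^{1/2}$ at every vertex, where
$$y=\frac1{|V|}\sum_\tau|\delta\beta(\tau)|\in U,\qquad\|y\|_U\leq C\|\delta\beta\|_2.$$
Lemma \ref{point} now yields $\|g\|_4\leq2A\lambda^{1/s}\|g\|_4+C\|\delta\beta\|_2^{1/2}$. Hence $\|\beta\|_2\leq C\|\delta\beta\|_2\leq C\|\delta\alpha\|_2$. Since $w\beta-\alpha$ is a coboundary, (\ref{vec}) follows.

By Lemma \ref{two}, the reduced real homology of $\Sigma$ vanishes in degrees less than $n$. So the cycle $f$ is a boundary. The annihilator of $\ker\partial_\Sigma\subset C_{j+1}(\Sigma;X)$ is $\delta C^j(\Sigma;X^*)$, because $\partial_\Sigma$ is a finite scalar matrix. By the Hahn--Banach theorem,
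$$\inf\{\|f'\|_2:\partial_\Sigma f'=f\}=\sup\{\langle\alpha,f\rangle:\|\delta\alpha\|_2\leq1\},$$
the pairing being normalized by $1/|V|$. As $f$ annihilates coboundaries, (\ref{vec}) bounds the right side by $C\|f\|_2$.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a Banach space with l.u.st.\ whose dual has finite cotype. Then $\Ext^n(X,\R)=0$ for every $n\geq1$. In particular, this holds for every $\mathcal L_\infty$-space.
\end{thm}

\begin{proof}
Fix $n$, a number $0<p<1$ and a $p$-resolution $P$ of $X$. Let $\psi\in P_n^*$ satisfy $\psi d=0$. There is a linear form $\bar\psi$ on $dP_n$ such that $\psi=\bar\psi d$. We claim that every boundary $u=\sum_xu_x[x]\in\partial B_{n+1}(X)$ satisfies
\begin{equation}\label{claim}
|\bar\psi\theta_{n-1}u|\leq C\sum_x|u_x|(1+\|x\|)^2.
\end{equation}
Granting this, the Hahn--Banach theorem gives a function $b$ on $X^n$ with $|b(x)|\leq C(1+\|x\|)^2$ and $b\partial=\bar\psi\theta_{n-1}\partial=\psi\theta_n$. Proposition \ref{comp} then concludes the proof.

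\emph{Step 1: reduction to two probability measures.} By the normalization theorem for simplicial abelian groups \cite[Thm.~III.2.4]{GJ}, there is a map $D:B_n(X)\to B_{n+1}(X)$ such that, for every cycle $u$, all faces $\partial_i(u-\partial Du)$ vanish. Being natural, $D$ is a fixed integer combination of compositions of face maps and insertions of a zero entry. So $D$ and $\partial D$ are bounded for the weighted norm on the right of (\ref{claim}). Also $\bar\psi\theta_{n-1}\partial Du=\psi\theta_nDu$ is bounded by a multiple of that norm, by (\ref{theta}). We may therefore assume that $\partial_iu=0$ for all $i$.

The coefficients of $u$ then add up to zero. After scaling, $u=\mu^+-\mu^-$, where $\mu^\pm$ are probability measures on $X^n$ with disjoint finite supports and with the same image under each $\partial_i$. They have the same barycentre. For $n\geq2$ this follows by looking at $\partial_0$ and $\partial_n$, and for $n=1$ it holds because $u$ is a boundary. Let $\check\mu$ be the image of $\mu$ under $x\mapsto-x$, and set
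$$\nu^+=\tfrac12(\mu^++\check\mu^-),\qquad\nu^-=\tfrac12(\mu^-+\check\mu^+).$$
These measures have barycentre $0$, and they still have the same image under each $\partial_i$. Since $\theta$ is odd, $\theta_{n-1}(\nu^+-\nu^-)=\theta_{n-1}u$. Put
$$\rho^2=\int\|x\|^2\,d(\nu^++\nu^-)=\sum_x|u_x|\,\|x\|^2.$$
As $\rho\leq1+\rho^2$, it is enough to prove that $|\bar\psi\theta_{n-1}(\nu^+-\nu^-)|\leq C\rho$.

\emph{Step 2: a second resolution.} Take $n$-dimensional complexes $\Sigma$ as in Lemma \ref{fill}, and form
$$Q_j=\bigoplus_{i=0}^jC_i(\Sigma;P_{j-i}),\qquad\mathbf d=\partial_\Sigma+(-1)^id,$$
with the sum of the quasi-norms $\|\cdot\|_2$. Augment this complex by sending $y\in Q_0$ to the mean of $\pi y$ over $V$. We check that every cycle $y=(y_0,\dots,y_j)$ of the augmented complex, with $0\leq j<n$, equals $\mathbf dy'$ for some $y'$ with $\|y'\|\leq C\|y\|$.

The chain $\pi y_j\in C_j(\Sigma;X)$ is a cycle. Fill it by Lemma \ref{fill}, and lift the filling cube by cube to $y'_{j+1}\in C_{j+1}(\Sigma;P_0)$. Then solve
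$$(-1)^idy_i'=y_i-\partial_\Sigma y'_{i+1}$$
successively for $i=j,\dots,0$, using bounded selections cube by cube. This is possible because the right side takes values in $\ker\pi$ when $i=j$, and in $\ker d$ afterwards, by $\mathbf dy=0$. The degrees of $\Sigma$ are fixed, so $\partial_\Sigma$ is bounded on chains with values in a $p$-Banach space, uniformly in $\Sigma$. This gives the estimate.

Let $\Av:Q_j\to P_j$ send $y$ to the mean of $y_0$ over $V$. It is a chain map, since the boundary of a $1$-chain has mean zero. We make no claim on its norm, but the linearity of $\psi$ gives
\begin{equation}\label{av}
|\psi\Av y|\leq\|\psi\|\,\|y\|\qquad(y\in Q_n).
\end{equation}

\emph{Step 3: independent copies.} Let $F\subset X$ be a finite dimensional subspace such that $\nu^\pm$ are supported in $F^n$, and let $\ell:F\to P_0$ be a linear selection for $\pi$. We view $\mathbf x\in(F^V)^m$ as a function $V\to F^m$, write $\bar{\mathbf x}\in F^m$ for its mean, and put
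$$\omega(\mathbf x)=\|\mathbf x\|_2+\|\ell\|\,\|\bar{\mathbf x}\|.$$
Note that $\omega(\partial_i\mathbf x)\leq2\omega(\mathbf x)$. Define $\varphi_j:B_{j+1}(F^V)\to C_0(\Sigma;P_j)\subset Q_j$ by
$$\varphi_0[\mathbf x](v)=\theta_0[\mathbf x(v)]-\ell\bar{\mathbf x},\qquad\varphi_j[\mathbf x](v)=\theta_j[\mathbf x(v)]\quad(j\geq1).$$
This is a chain map, because $\mathbf x\mapsto\ell\bar{\mathbf x}$ is additive. The augmentation annihilates $\varphi_0$, and $\|\varphi_j[\mathbf x]\|\leq C\omega(\mathbf x)$. Applying Step 2 inductively to the cycles $\varphi_j[\mathbf x]-h_{j-1}\partial[\mathbf x]$, with $h_{-1}=0$, we get linear maps $h_j:B_{j+1}(F^V)\to Q_{j+1}$ for $0\leq j<n$ such that
$$\varphi_j=\mathbf dh_j+h_{j-1}\partial,\qquad\|h_j[\mathbf x]\|\leq C\omega(\mathbf x).$$
Here $C$ does not depend on $F$, $\ell$ or $\Sigma$.

Consider the difference of product measures
$$\mathbf u=(\nu^+)^{\otimes V}-(\nu^-)^{\otimes V}\in B_n(F^V).$$
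The two products have the same image under each $\partial_i$, so $\partial\mathbf u=0$. Each coordinate has law $\nu^\pm$, and the expectation of $\bar{\mathbf x}$ is zero. Therefore
$$\theta_{n-1}(\nu^+-\nu^-)=\Av\varphi_{n-1}\mathbf u=d\Av h_{n-1}\mathbf u.$$
By (\ref{av}) and the Cauchy--Schwarz inequality,
$$|\bar\psi\theta_{n-1}(\nu^+-\nu^-)|\leq C\sum_\pm\int\omega\,d(\nu^\pm)^{\otimes V}\leq2C\rho+C\|\ell\|\sum_\pm\int\|\bar{\mathbf x}\|\,d(\nu^\pm)^{\otimes V}.$$
Keep $F$ and $\ell$ fixed and let $|V|\to\infty$. The last integrals tend to zero by the law of large numbers in the finite dimensional space $F^n$. This proves (\ref{claim}).
\end{proof}

For these spaces, then, admitting non-locally convex middle terms neither creates new extensions nor identifies old ones.

\begin{prop}\label{agree}
Let $X$ be as in Theorem \ref{main}. For every Banach space $Y$ and every $n\geq1$, the natural map $\Ext_1^n(X,Y)\to\Ext^n(X,Y)$ is bijective.
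\end{prop}

\begin{proof}
Let $P_j=\ell_p(I_j)$ form a $p$-resolution of $X$, with $p<1$. By Theorem \ref{main} and Proposition \ref{comp}, the complex $0\to X^*\to P_0^*\to P_1^*\to\cdots$ is exact. It is the dual of the complex of Banach envelopes
$$\cdots\to\ell_1(I_1)\to\ell_1(I_0)\to X\to0,$$
which is therefore a $1$-resolution. The inclusions $\ell_p(I_j)\to\ell_1(I_j)$ induce bijections between the spaces of operators into $Y$. So $\Ext_1^n(X,Y)\to\Ext_p^n(X,Y)$ is bijective for every $p<1$, and we pass to the limit.
\end{proof}

\noindent\textbf{Question.} Does the conclusion of Theorem \ref{main} hold for the disc algebra when $n\geq2$? Lemma \ref{point} is applied one coordinate at a time, and we have no substitute for this in the absence of l.u.st.

\section{Converse results for $\ell_1$ and consequences for $K$-spaces}

Kalton, Ribe and Roberts showed independently that $\ell_1$ is not a $K$-space (see \cite{Kal,Rib,CC}), and the case $n=2$ of the next result for $X=\ell_1$ is in \cite{CCCFG}. We use Ribe's sequence
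$$0\to\R\to\mathcal R\to\ell_1\to0.$$
The space $\mathcal R$ is the completion of $\R\times c_{00}$ under the quasi-norm $|t-\Phi(x)|+\|x\|_1$, where
$$\Phi(x)=\Big(\sum_ix_i\Big)\log_2\Big|\sum_ix_i\Big|-\sum_ix_i\log_2|x_i|.$$
For a nonempty finite set $D\subset\N$, put $x_D=1_D/|D|$ and $\tilde x_D=(\log_2|D|,x_D)\in\mathcal R$. Then $\|\tilde x_D\|=1$, and if $D',D''$ are two halves of $D$,
\begin{equation}\label{ribe}
\tilde x_D-\tfrac12(\tilde x_{D'}+\tilde x_{D''})=(1,0).
\end{equation}

\begin{prop}\label{nonzero}
If $X$ is a Banach space whose dual does not have finite cotype, then $\Ext^n(X,\R)\neq0$ for every $n\geq1$.
\end{prop}

\begin{proof}
We define $n$-extensions
$$\mathbf Z^n:\qquad0\to Z_n=\R\to Z_{n-1}\to\dots\to Z_0\to\ell_1(\N^n)\to0$$
by induction. The first is Ribe's sequence. Taking $\ell_1$-sums preserves exactness, and we let $\mathbf Z^{n+1}$ be the splice of Ribe's sequence with $\ell_1(\mathbf Z^n)$:
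$$0\to\R\to\mathcal R\to\ell_1(Z_{n-1})\to\dots\to\ell_1(Z_0)\to\ell_1(\N^{n+1})\to0.$$

Fix $k\geq1$. Let $W_0$ have a basis $(a_D)$ indexed by the dyadic subintervals of $\{1,\dots,2^k\}$, and let $W_1$ have a basis $(b_D)$ indexed by those with $|D|>1$. Put $\partial b_D=a_D-\frac12(a_{D'}+a_{D''})$, and augment this complex $W$ by $a_D\mapsto x_D$. Its tensor power $W^{\otimes n}$ has an augmentation $\epsilon$ with values in $\ell_1^m\subset\ell_1(\N^n)$, where $m=2^{kn}$.

There is a chain map $\varphi:W^{\otimes n}\to\mathbf Z^n$ over $\epsilon$ that sends the product basis into the unit balls and satisfies $\varphi_n(b_{D_1}\otimes\dots\otimes b_{D_n})=1$. For $n=1$ take $\varphi_0a_D=\tilde x_D$ and use (\ref{ribe}). To pass from $n$ to $n+1$, let $y\in W^{\otimes n}$ have degree $j$ and set
$$\varphi'(a_D\otimes y)=\begin{cases}x_D\otimes\varphi_jy&j<n,\\(\varphi_ny)\,\tilde x_D&j=n,\end{cases}\qquad
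\varphi'(b_D\otimes y)=\begin{cases}0&j<n,\\\varphi_ny&j=n.\end{cases}$$
The chain identity on $a_D\otimes y$ follows from that of $\varphi$. On $b_D\otimes y$ it reduces to $x_D=\frac12(x_{D'}+x_{D''})$ if $j<n$, and to (\ref{ribe}) if $j=n$.

Now fix $n$, and choose $p<1$ such that all terms of $\mathbf Z^n$ are $p$-normable. Give each term of $W^{\otimes n}$ the $\ell_p$ quasi-norm of its product basis. The differentials are then bounded independently of $k$, as are all the operators constructed below.

By the Maurey--Pisier theorem \cite[Ch.~14]{DJT}, $X^*$ contains the spaces $\ell_\infty^m$ uniformly. These embeddings are adjoints of surjections $v:X\to\ell_1^m$, which have uniformly bounded linear right inverses $u$. Let $P$ be a $p$-resolution of $X$. Lift $v$ to a chain map $\beta:P\to\mathbf Z^n$, and lift $u\epsilon$ to a chain map $\gamma:W^{\otimes n}\to P$. Both $\varphi$ and $\beta\gamma$ lie over $\epsilon$, so they are homotopic. In the top degree this says that $\varphi_n-\beta_n\gamma_n=h\partial$ for a functional $h$.

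Suppose that $\Ext^n(X,\R)=0$. By Proposition \ref{comp} and the open mapping theorem, $\beta_n=\xi d$ with $\xi\in P_{n-1}^*$ bounded independently of $k$. Thus $\varphi_n=(\xi\gamma_{n-1}+h)\partial$. A functional has the same norm on $\ell_p$ as on $\ell_1$, and so
$$|\varphi_nz|\leq C\|\partial z\|_{\ell_1}$$
for all $z$ of degree $n$, with $C$ independent of $k$.

Let $w=\sum_{|D|>1}2^{-k}|D|\,b_D$. Its coefficients are positive and add up to $k$, while $\partial w$ telescopes and has $\ell_1$-norm $2$. For $z=w^{\otimes n}$ we obtain $k^n\leq2Cnk^{n-1}$, which is false for large $k$.
\end{proof}

Theorem \ref{main} and Propositions \ref{agree} and \ref{nonzero}, together with the fact that $\Ext_1^n(X,\R)=0$ by the Hahn--Banach theorem, give the complete answer for spaces with l.u.st.

\begin{thm}\label{dich}
For a Banach space $X$ with l.u.st., the following are equivalent.
\begin{enumerate}
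\item $X^*$ has finite cotype.
\item $\Ext^n(X,\R)=0$ for some $n\geq1$.
\item $\Ext^n(X,\R)=0$ for every $n\geq1$.
\item The natural map $\Ext_1^n(X,Y)\to\Ext^n(X,Y)$ is bijective for every Banach space $Y$ and every $n\geq1$.
\end{enumerate}
\end{thm}

Vanishing in degree two already has consequences for ordinary twisted sums.

\begin{prop}
Let $0\to Y\to Z\to X\to0$ be an exact sequence of quasi-Banach spaces, with $X$ as in Theorem \ref{main}. Then the restriction map $\Ext^n(Z,\R)\to\Ext^n(Y,\R)$ is bijective for every $n\geq1$. In particular, $Y$ is a $K$-space if and only if $Z$ is.
\end{prop}

\begin{proof}
In the long exact sequence, the restriction map is preceded by $\Ext^n(X,\R)$ and followed by $\Ext^{n+1}(X,\R)$. Both are zero.
\end{proof}

For instance, the kernel of any quotient map from a $K$-space onto $c_0$ is a $K$-space. The same holds for every subspace of an $\mathcal L_\infty$-space whose quotient is isomorphic to a Banach lattice, since the dual of that lattice embeds in an $\mathcal L_1$-space.

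We close by showing that l.u.st.\ cannot be omitted from Theorem \ref{dich}, and that for general Banach spaces vanishing in the first $m$ degrees does not imply vanishing in the next.

\begin{prop}\label{levels}
For every $m\geq1$ there is a separable Banach space $X_m$, whose dual has cotype $2$, such that $\Ext^n(X_m,\R)=0$ for $1\leq n\leq m$ and $\Ext^n(X_m,\R)\neq0$ for all $n>m$.
\end{prop}

\begin{proof}
Let $X_0=\ell_1$, and let $X_{m+1}$ be the quotient of $C[0,1]$ by an isometric copy of $X_m$. Its dual is a subspace of an $L_1$-space, so it has cotype $2$. Apply Theorem \ref{main} to $C[0,1]$ in the long exact sequence of
$$0\to X_m\to C[0,1]\to X_{m+1}\to0.$$
Functionals on $X_m$ extend to $C[0,1]$, so $\Ext^1(X_{m+1},\R)=0$. For $n\geq1$ we get $\Ext^{n+1}(X_{m+1},\R)\simeq\Ext^n(X_m,\R)$. The assertion follows by induction from Proposition \ref{nonzero} applied to $\ell_1$.
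\end{proof}

\begin{thebibliography}{99}

\bibitem{BBBS} S. Bader, S. Bader, U. Bader and R. Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.

\bibitem{Bro} K. S. Brown, \emph{Cohomology of groups}, Grad. Texts in Math. 87, Springer, 1982.

\bibitem{CC} F. Cabello S\'anchez and J. M. F. Castillo, \emph{Homological methods in Banach space theory}, Cambridge Univ. Press, 2023.

\bibitem{CCCFG} F. Cabello S\'anchez, J. M. F. Castillo, W. H. G. Corr\^ea, V. Ferenczi and R. Garc\'ia, \emph{On the $\Ext^2$-problem for Hilbert spaces}, J. Funct. Anal. 280 (2021); arXiv:1908.06529.

\bibitem{DJT} J. Diestel, H. Jarchow and A. Tonge, \emph{Absolutely summing operators}, Cambridge Univ. Press, 1995.

\bibitem{DLV} I. Dinur, T.-C. Lin and T. Vidick, \emph{Expansion of high-dimensional cubical complexes with application to quantum locally testable codes}, Proc. FOCS 2024.

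\bibitem{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. 37 (2024), 39--68.

\bibitem{GJ} P. G. Goerss and J. F. Jardine, \emph{Simplicial homotopy theory}, Birkh\"auser, 1999.

\bibitem{Gro} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010), 416--526.

\bibitem{JL} B. W. Jordan and R. Livn\'e, \emph{The Ramanujan property for regular cubical complexes}, Duke Math. J. 105 (2000), 85--103.

\bibitem{Kal} N. J. Kalton, \emph{The three space problem for locally bounded $F$-spaces}, Compositio Math. 37 (1978), 243--276.

\bibitem{KalH} N. J. Kalton, \emph{Quasi-Banach spaces}, Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1099--1130.

\bibitem{KR} N. J. Kalton and J. W. Roberts, \emph{Uniformly exhaustive submeasures and nearly additive set functions}, Trans. Amer. Math. Soc. 278 (1983), 803--816.

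\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016), 250--287.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces II}, Springer, 1979.

\bibitem{Lod} J.-L. Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.

\bibitem{Lub} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.

\bibitem{Mey} R. Meyer, \emph{Combable groups have group cohomology of polynomial growth}, Q. J. Math. 57 (2006), 241--261.

\bibitem{Pis} G. Pisier, \emph{Some applications of the complex interpolation method to Banach lattices}, J. Analyse Math. 35 (1979), 264--281.

\bibitem{Pis2} G. Pisier, \emph{Complex interpolation between Hilbert, Banach and operator spaces}, Mem. Amer. Math. Soc. 208 (2010), no. 978.

\bibitem{Rib} M. Ribe, \emph{Examples for the nonlocally convex three space problem}, Proc. Amer. Math. Soc. 73 (1979), 351--355.

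\bibitem{Sch} P. Scholze, \emph{Lectures on analytic geometry} (joint work with D. Clausen), lecture notes, Bonn, 2019--2020.

\bibitem{Tre} N. Trejo-Arroyo, \emph{Universal $\delta$-functors and relative injective objects in the category of $p$-Banach spaces}, arXiv:2609.15226.

\end{thebibliography}

\end{document}
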